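\documentclass[letterpaper,10pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathbb{M}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{Orbits closeness and logarithm laws for unipotent flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a unipotent flow on a $D$-dimensional finite volume quotient of a simple linear Lie group, we prove that the shortest distance between two typical orbits of length $T$ is $T^{-2/(D-1)+o(1)}$, and that the time needed to hit, or return to, a typical ball of radius $r$ is $r^{-(D-1)+o(1)}$. These flows have zero entropy and mix only polynomially. We also treat time-one maps and horocycle flows on spaces of translation surfaces. As a consequence, the generic Diophantine exponent of every lattice of $\SL_2(\R)$ acting on the plane is $1/2$. An example shows that a spectral gap alone does not give these laws.
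\end{abstract}

\maketitle

\section{Introduction}

Quantitative recurrence asks how quickly typical orbits approach a given point, their own starting point, or one another. For a flow $\Psi_t$ on a metric space $(X,d)$, preserving a probability measure $\nu$, the relevant quantities are
$$\tau_r(x,y):=\inf\{t\ge 1: d(\Psi_t x,y)<r\},\qquad \m_T(x,y):=\min_{0\le t,t'\le T}d(\Psi_t x,\Psi_{t'}y).$$
The second was introduced for maps by Barros, Liao and Rousseau \cite{BLR}, as a dynamical version of the longest common substring of two sequences. It is related to the lower correlation dimension
$$\underline C_\nu:=\liminf_{r\to0}\frac{\log\int\nu(B(x,r))\,d\nu(x)}{\log r}.$$
For flows, Rousseau and Todd \cite[Theorem 4.1]{RT} proved the following.

\begin{theorem}\label{thm:RT}
If the flow is Lipschitz, has bounded speed and $\underline C_\nu>1$, then
$$\limsup_{T\to\infty}\frac{\log\m_T(x,y)}{-\log T}\le\frac2{\underline C_\nu-1}\qquad \nu\times\nu\text{-a.e. }x,y.$$
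\end{theorem}

The reverse inequality requires close encounters to actually happen. This has been proved under rapid mixing hypotheses \cite{BLR,GRS,KKPT}. Rousseau and Todd asked how far such hypotheses can be weakened. They treated slowly mixing systems with a rapidly mixing induced system, and gave a mixing skew product, without such an induced system, for which equality fails. This leaves open the systems whose slow mixing cannot be removed by inducing. The basic examples are horocycle flows and, more generally, unipotent flows on homogeneous spaces, which have zero entropy and polynomial decay of correlations.

In this paper we prove that for \emph{every unipotent flow on every finite volume quotient of a simple linear Lie group}, of dimension $D$, and for almost all $x,y$,
\begin{equation}\label{eq:close}
\lim_{T\to\infty}\frac{\log\m_T(x,y)}{-\log T}=\frac2{D-1},
\end{equation}
\begin{equation}\label{eq:hit}
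\lim_{r\to0}\frac{\log\tau_r(x,y)}{-\log r}=D-1,
\end{equation}
\begin{equation}\label{eq:ret}
\lim_{r\to0}\frac{\log\tau_r(x,x)}{-\log r}=D-1.
\end{equation}
This is Theorem~\ref{thm:simple}. It has no arithmetic hypothesis and no hypothesis on the size of the spectral gap. For the time-one map, \eqref{eq:close} and \eqref{eq:hit} hold with $D$ in place of $D-1$. The same method applies to horocycle flows on spaces of translation surfaces.

The logarithm law for hitting times is known under superpolynomial mixing \cite{Gal}. For unipotent flows, logarithm laws are known for cusp neighbourhoods \cite{AM}, and for targets invariant under a maximal compact subgroup \cite{Kel1,KY}. Small balls have no such invariance. Already for a lattice $\Gamma<\SL_2(\R)$, \eqref{eq:hit} amounts to finding the generic rate at which an orbit $\Gamma\xi\subset\R^2$ approximates a point $\zeta$. This was studied by Laurent and Nogueira \cite{LN}, Maucourant and Weiss \cite{MW}, Ghosh, Gorodnik and Nevo \cite{GGN}, and Kelmer \cite{Kel2}. The generic exponent is at most $1/2$, and the best lower bound we know of, even for $\SL_2(\Z)$, is $1/3$. We obtain, for every lattice and almost all $\xi,\zeta$,
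\begin{equation}\label{eq:plane}
\min\{|\gamma\xi-\zeta|:\gamma\in\Gamma,\ \|\gamma\|\le N\}=N^{-1/2+o(1)}.
\end{equation}

As in \cite{GGN,Kel1}, we estimate the variance of an ergodic average. A ball of radius $r$ involves about $1/r$ characters of $\SO(2)$, and the usual decay of matrix coefficients loses this factor. To recover it, we decompose the target according to its frequency along the geodesic direction. The low frequency pieces have small norm, and the high frequency pieces are controlled by an exact commutation identity. Identities of this kind go back to Ratner \cite{Rat}, and rescaled Sobolev norms were used for horocycle flows in \cite{FFT}. Exceptional eigenvalues are handled by averaging over the target, in the spirit of Sarnak's density approach, see \cite{JK}.

Section~\ref{sec:main} contains the results for general actions of $\SL_2(\R)$, Section~\ref{sec:maps} treats discrete time, and Section~\ref{sec:egs} gives the applications. In Section~\ref{sec:remote} we construct polynomially mixing unipotent flows for which \eqref{eq:close} fails.

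\section{Main results and proofs for flows}\label{sec:main}

\subsection{The main theorems}

Let $X$ be a manifold of dimension $D$, and $d$ the distance given by a continuous Riemannian or Finsler metric. Suppose that $H=\SL_2(\R)$ acts smoothly and locally freely on $X$, so that $D\ge3$, and preserves a probability measure $\nu$ with a smooth positive density. Write
$$u_t=e^{tU}=\begin{pmatrix}1&t\\0&1\end{pmatrix},\quad a_\theta=e^{\theta A}=\begin{pmatrix}e^{\theta/2}&0\\0&e^{-\theta/2}\end{pmatrix},\quad v_\eta=e^{\eta V}=\begin{pmatrix}1&0\\\eta&1\end{pmatrix}.$$
Our flow is $\Psi_tx=u_tx$. Let $\pi(g)f=f\circ g^{-1}$ be the representation of $H$ on $L^2(\nu)$. On $\SO(2)$-invariant functions, the Casimir operator is the hyperbolic Laplacian $\Delta\ge0$ along the orbits.

\begin{definition}
The action is \emph{almost tempered} if $\ker\Delta$ consists of the constants and, for every $\eps>0$, the spectral subspace of $\Delta$ for $[0,\frac14-\eps]$ is finite dimensional. It is \emph{tempered} if the spectral subspace for $[0,\frac14)$ consists of the constants.
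\end{definition}

\begin{theorem}\label{thm:hit}
Assume that the action is almost tempered. Then \eqref{eq:hit} holds for $\nu\times\nu$-a.e.\ $x,y$, and \eqref{eq:ret} holds for $\nu$-a.e.\ $x$. If the action is tempered, then \eqref{eq:hit} holds for every $y$ and $\nu$-a.e.\ $x$.
\end{theorem}

For two orbits we also need the following closing condition, which we will check in all our applications.

\begin{itemize}
\item[(C)] There are a compact set $O\subset X$ and constants $c,C>0$ such that, for every small $r$, some measurable $O_r\subset O$ satisfies $\nu(O_r)\ge c$ and
$$\int_{|\theta|\le c}\int_{|t|\le c/r}\nu\{x\in O_r:d(x,a_\theta u_tx)<r\}\,dt\,d\theta\le Cr^2.$$
\end{itemize}

Since we assume nothing about $X$ at infinity, for a compact set $Z$ we let $\m_T^Z$ be defined like $\m_T$, with the extra requirement $u_tx\in Z$.

\begin{theorem}\label{thm:close}
Assume that the action is almost tempered and satisfies {\upshape(C)}. Then for every sufficiently large compact set $Z$,
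$$\lim_{T\to\infty}\frac{\log\m^Z_T(x,y)}{-\log T}=\frac2{D-1}\qquad\nu\times\nu\text{-a.e. }x,y.$$
If moreover Theorem~\ref{thm:RT} applies and $\underline C_\nu=D$, then \eqref{eq:close} holds almost everywhere.
\end{theorem}

We write $\lesssim$ for an inequality up to a constant which may depend on fixed data, such as a compact set or an exponent $\eps$, but not on radii or times. On a compact subset of $X$ we have $\nu(B(x,r))\asymp r^D$ for small $r$, bounded subsets of $H$ act by uniformly Lipschitz maps, and $d(x,gx)\asymp\|g-e\|$ for $g$ near the identity $e$. The last property has the following consequence.

\begin{itemize}
\item[(L)] For $x\in X$ and $y$ in a fixed compact set, the elements $g$ of a fixed bounded subset of $H$ with $gx\in B(y,r)$ are covered by $O(1)$ balls of radius $O(r)$.
\end{itemize}
Indeed, if $g,g'$ are two such elements, then $g'g^{-1}$ moves $gx$ by less than $2r$. So it is either $O(r)$-close to $e$ or bounded away from $e$.

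\subsection{Horocycle averages in a unitary representation}

In this subsection $\pi$ is any unitary representation of $H$. A \emph{weight vector} is an eigenvector of $\SO(2)$. We will use the hypothesis that, for a fixed $\kappa\in(0,1)$,
\begin{equation}\label{eq:decay}
|\langle\pi(u_t)w,w\rangle|\lesssim(1+|t|)^{\kappa-1}\|w\|^2\qquad\text{for all weight vectors }w.
\end{equation}
For a function $q$ on $\R$ and $L>0$, put $q_L(t)=L^{-1}q(t/L)$. Fix smooth probability densities $p$, supported in $[-\frac23,-\frac13]$, and $\beta$, compactly supported in $(-1,1)$. Let $P_L=\int p_L(t)\pi(u_t)\,dt$. For a smooth vector $w$, let $\|w\|_\delta$ be the largest of the norms $\|Yw\|$, where $Y$ is a product of at most two of the operators $\delta U,\delta A,V$.

\begin{lemma}\label{lem:key}
Assume \eqref{eq:decay}. For $L\ge2$ and $0<\delta\le\frac12$,
\begin{align*}
\|P_Lw\|^2&\lesssim\delta^{-1}L^{\kappa-1}\|w\|_\delta^2,\\
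\|P_L\,\delta Uw\|^2+\|P_L\,\delta Aw\|^2&\lesssim\delta\,|\log\delta|\,L^{\kappa-1}\|w\|_\delta^2.
\end{align*}
\end{lemma}

\begin{proof}
Normalise $\|w\|_\delta=1$, and write $c_{f,g}(t)=\langle\pi(u_t)f,g\rangle$. Decompose $w=\sum_mw_m$ into weight vectors, with $(U-V)w_m=imw_m$. Then $\sum(1+\delta^2m^2)\|w_m\|^2\lesssim1$, so $\sum\|w_m\|\lesssim\delta^{-1/2}$ by Cauchy--Schwarz. The operator $Q=(1-LU)^{-1}$ satisfies $\|Qf\|^2=\frac1{2L}\int e^{-|t|/L}c_{f,f}(t)\,dt$. Applying \eqref{eq:decay} to each $w_m$ gives $\|Qw\|^2\lesssim\delta^{-1}L^{\kappa-1}$. A fixed $q\in C_c^\infty(\R)$ has $|\hat q(\lambda)|\lesssim(1+\lambda^2)^{-1}$, so by the spectral theorem
\begin{equation}\label{eq:crude}
\Big|\int q_L\,c_{w,w}\,dt\Big|\lesssim\|Qw\|^2\lesssim\delta^{-1}L^{\kappa-1}.
\end{equation}
From now on let $q$ be the autocorrelation of $p$, so that $\|P_Lf\|^2=\int q_L\,c_{f,f}\,dt$. Then \eqref{eq:crude} is the first claim. An integration by parts gives $\|P_LUw\|\lesssim L^{-1}$, so it remains to treat $Aw$.

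We have
\begin{equation}\label{eq:Ad}
\Ad(u_t)A=A-tU,\qquad\Ad(u_t)V=V+2tA-t^2U.
\end{equation}
Put $\mathcal D=-t\frac{d}{dt}$ and $e_{f,g}=c_{Af,g}-c_{f,Ag}$. Since $U,A,V$ are skew-symmetric, \eqref{eq:Ad} gives, for smooth vectors $f,g$,
\begin{equation}\label{eq:ident}
c_{Af,g}+c_{f,Ag}=\mathcal Dc_{f,g},\qquad c_{Vf,g}+c_{f,Vg}=t\,e_{f,g}.
\end{equation}
By the first identity, $2c_{Aw,Aw}=\mathcal Dc_{w,Aw}+e_{w,Aw}$ and $2c_{w,Aw}=\mathcal Dc_{w,w}-e_{w,w}$. Hence
\begin{equation}\label{eq:main-id}
4c_{Aw,Aw}=\mathcal D^2c_{w,w}-\mathcal De_{w,w}+2e_{w,Aw}.
\end{equation}
The definition of $e_{f,g}$ and the second identity give
$$|e_{w,w}(t)|+|e_{w,Aw}(t)|\lesssim\delta^{-1}\min(\delta^{-1},|t|^{-1}).$$
Now integrate \eqref{eq:main-id} against $q_L$. Integrating $\mathcal D$ by parts only replaces $q$ with $(tq)'$. So \eqref{eq:crude} applies to the first term, and
$$\|P_LAw\|^2\lesssim\delta^{-1}L^{\kappa-1}+\delta^{-1}L^{-1}\log(L/\delta)\lesssim\delta^{-1}|\log\delta|\,L^{\kappa-1}.\qedhere$$
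\end{proof}

For $F\in C_c^\infty((-1,1)^3)$ define
$$B_\delta(F)=\int\delta^{-2}F(t/\delta,\theta/\delta,\eta)\,\pi(u_ta_\theta v_\eta)\,dt\,d\theta\,d\eta,\qquad B_\delta=B_\delta(\beta\otimes\beta\otimes\beta).$$
Fix $\delta_0\in(0,\frac12]$ and put $\delta_j=2^{-j}\delta_0$.

\begin{proposition}\label{prop:key}
There are finite families $\mathcal F_j\subset C_c^\infty((-1,1)^3)$, with cardinalities and supremum norms bounded independently of $j$, with the following property. If $\pi$ satisfies \eqref{eq:decay}, then for all $L\ge2$, $J\ge1$ and all vectors $f$,
$$\|P_LB_{\delta_J}f\|^2\lesssim J^2L^{\kappa-1}\sum_{j=0}^{J}\delta_j\sum_{F\in\mathcal F_j}\|B_{\delta_j}(F)f\|^2.$$
\end{proposition}

\begin{proof}
We may assume that $f$ is smooth. By \eqref{eq:Ad}, on $\pi(u_ta_\theta v_\eta)f$ the generators act as
$$U=\partial_t,\qquad A=\partial_\theta+t\partial_t,\qquad V=e^\theta\partial_\eta-2t\partial_\theta-t^2\partial_t.$$
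Integrating by parts, each of $\delta U,\delta A,V$ therefore sends $B_\delta(F)f$ to some $B_\delta(F')f$. Here $F\mapsto F'$ is a first order differential operator whose coefficients, and their derivatives, are bounded uniformly in $\delta$.

Let $b$ be the compactly supported primitive of $\beta_{1/2}-\beta$. Then
$$B_{\delta/2}-B_\delta=B_\delta(b'\otimes\beta_{1/2}\otimes\beta)+B_\delta(\beta\otimes b'\otimes\beta).$$
Since $\partial_t=U$ and $\partial_\theta=A-tU$, another integration by parts gives
$$B_{\delta/2}-B_\delta=\delta U\,B_\delta(F_{1,\delta})+\delta A\,B_\delta(F_{2,\delta}),$$
with $F_{1,\delta},F_{2,\delta}$ bounded in $C^2$. Let $\mathcal F_j$ consist of the functions obtained from $\beta\otimes\beta\otimes\beta$, $F_{1,\delta_j}$ and $F_{2,\delta_j}$ by at most two of the operations $F\mapsto F'$, with $\delta=\delta_j$. Write
$$B_{\delta_J}f=B_{\delta_0}f+\sum_{j<J}(B_{\delta_{j+1}}-B_{\delta_j})f.$$
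Apply the first bound of Lemma~\ref{lem:key} to the first term, and the second bound to the others. Since $|\log\delta_j|\lesssim J$, Cauchy--Schwarz completes the proof.
\end{proof}

We recall some facts from \cite{Kna,CHH}. A nontrivial irreducible unitary representation of $H$ is either tempered, or a complementary series $\pi_s$ with $0<s<1$, on which $\Delta=(1-s^2)/4$. For a unit weight vector $w$, the coefficient $|\langle\pi(g)w,w\rangle|$ is at most $\Xi(g)$ in the first case and at most $\|g\|^s\,\Xi(g)$ in the second. Here $\Xi(g)\lesssim\|g\|^{-1}\log(2\|g\|)$ is the Harish-Chandra function. The character of $\pi_s$ is a function $\Theta$ of the trace $z$, which vanishes for $|z|<2$ and satisfies $0\le\Theta(z)\lesssim|z|^s(z^2-4)^{-1/2}$ for $|z|>2$.

\begin{lemma}\label{lem:HS}
For $\pi=\pi_s$, $L\ge2$ and $\delta\le\frac12$, the Hilbert--Schmidt norm satisfies
$$\|P_LB_\delta\|_{\HS}^2\lesssim L^{-1/2}+L^{s-1}.$$
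\end{lemma}

\begin{proof}
The operator is the average of $\pi(g)$, $g=u_ta_\theta v_\eta$, where $t,\theta,\eta$ are independent with densities $p_L*\beta_\delta$, $\beta_\delta$, $\beta$. So its squared norm is the mean value of the character at $gg'^{-1}$, where $g'$ is an independent copy of $g$. The trace of $gg'^{-1}$ is
$$2\cosh\tfrac{\theta-\theta'}2+e^{-(\theta+\theta')/2}(t-t')(\eta-\eta').$$
Fix $\theta,\theta',\eta,\eta'$ and put $\ell=L|\eta-\eta'|$. The trace then has density $O(1/\ell)$, supported within $O(\ell)$ of a bounded number. The integral of $\Theta$ over such an interval is $O(\ell^{1/2}+\ell^s)$. The conditional mean is thus $O(\ell^{-1/2}+\ell^{s-1})$, and it remains to integrate in $\eta,\eta'$.
\end{proof}

\subsection{Variance estimates}

We return to an almost tempered action on $X$. Fix $\eps\in(0,1)$ and a compact set $Z$, containing a neighbourhood of $O$ when (C) is assumed. For small $r$ put $\rho=c_1r$. Here $c_1\in(0,1)$ is so small that $(a_\theta v_\eta)^{\pm1}$ moves points near $Z$ by less than $r/4$ whenever $|\theta|,|\eta|\le3\rho$. The constant $\delta_0$ will be chosen in the next proof. Let $J$ be the least integer with $\delta_J\le\rho$. Define $\omega^T=p_T*\beta_{\delta_J/\rho}$ and
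\begin{equation}\label{eq:W}
W=\int\omega^T(t)\,\beta_{\delta_J}(\theta)\,\beta_\rho(\eta)\,\pi(u_ta_\theta v_\eta)\,dt\,d\theta\,d\eta.
\end{equation}
Thus, for large $T$, the value $Wf(x)$ is an average of values $f(hu_tx)$, where $T/4\le t\le3T/4$ and $h^{\pm1}$ moves points near $Z$ by less than $r/4$.

Our targets are
$$k_y=\frac{\one_{B(y,r)}}{\nu(B(y,r))}\quad(y\in Z),\qquad K(x,y)=r^{-D}\,\one_{\{x,y\in O_r,\ d(x,y)<r/4\}}.$$
By Schur's test, both kernels define operators of norm $O(1)$. Cutting $O_r$ into $O(r^{-D})$ sets of diameter less than $r/4$, Cauchy--Schwarz gives $\bar K:=\iint K\,d\nu\,d\nu\gtrsim1$.

\begin{proposition}\label{prop:var}
There is $\gamma>0$ such that the following hold for small $r$.
\begin{enumerate}
\item[(a)] If $r^{-(D-1)-\eps}\le T\le r^{-2D}$, then $\int_Z\|Wk_y-1\|^2\,d\nu(y)\lesssim r^\gamma$. If the action is tempered, then $\|Wk_y-1\|^2\lesssim r^\gamma$ for every $y\in Z$.
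\item[(b)] If {\upshape(C)} holds and $r^{-(D-1)/2-\eps}\le T\le r^{-2D}$, then $\|(W\otimes W)K-\bar K\|^2\lesssim r^\gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\kappa=\eps/(8D)$. Decompose $L^2(\nu)=\mathcal H_0\oplus\mathcal H_1\oplus\mathcal H_2$ into invariant subspaces, with orthogonal projections $\Pi_i$. Here $\mathcal H_0$ is the space of constants, and $\mathcal H_1$ is the sum of the finitely many $\pi_s$ with $s\ge\kappa/2$. By the facts recalled above, \eqref{eq:decay} holds on $\mathcal H_2$. In the tempered case $\mathcal H_1=0$.

We apply the previous subsection to $\pi^\rho(g)=\pi(aga^{-1})$, where $a=a_{-\log\rho}$. On each $\mathcal H_i$ this representation is unitarily equivalent to $\pi$, and
$$\pi^\rho(u_ta_\theta v_\eta)=\pi(u_{t/\rho}\,a_\theta\,v_{\rho\eta}).$$
From now on $P_L$ and $B_\delta(F)$ refer to $\pi^\rho$. Then $W=P_LB_{\delta_J}$ with $L=\rho T$. In both (a) and (b) we have $r^{-\eps}\lesssim L\le r^{-2D}$. Lemma~\ref{lem:HS} and Proposition~\ref{prop:key} give, for some $\gamma_1>0$,
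\begin{equation}\label{eq:exc}
\|W\Pi_1\|_{\HS}^2\lesssim r^{\gamma_1},
\end{equation}
\begin{equation}\label{eq:temp}
\|W\Pi_2f\|^2\lesssim r^{-\eps/3}L^{-1}\sum_{j\le J}\delta_j\sum_{F\in\mathcal F_j}\|B_{\delta_j}(F)f\|^2.
\end{equation}
For \eqref{eq:temp} we used that $\Pi_2$ commutes with $B_\delta(F)$.

(a) Let $\delta=\delta_j$ with $j\le J$, and $F\in\mathcal F_j$. In $B_\delta(F)$ the horocycle time runs over an interval of length $2\delta/\rho\ge1$, which we cover by unit intervals. So $|B_\delta(F)k_y|$ is at most a constant times an average of translates of
$$f_0=\delta^{-1}r^{-D}\int_0^1\int_{-\delta}^{\delta}\pi(u_ta_\theta)\one_{B(y,2r)}\,d\theta\,dt.$$
We have $\|f_0\|_1\lesssim1$, and $\|f_0\|_\infty\lesssim\delta^{-1}r^{2-D}$ by (L). Hence $\|B_\delta(F)k_y\|^2\lesssim\delta^{-1}r^{2-D}$. Since $L^{-1}\lesssim r^{D-2+\eps}$, \eqref{eq: temp} gives
$$\|W\Pi_2k_y\|^2\lesssim Jr^{2\eps/3}\lesssim r^{\eps/2}.$$
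Also $W\Pi_0k_y=1$. Finally, $\int_Z\|W\Pi_1k_y\|^2d\nu(y)$ is the squared Hilbert--Schmidt norm of the composition of $W\Pi_1$ with an operator of norm $O(1)$. It is therefore bounded by \eqref{eq:exc}.

(b) Regard $K$ as a symmetric operator. We claim that, for $\delta=\delta_j$ and $F\in\mathcal F_j$,
\begin{equation}\label{eq:BK}
\|B_\delta(F)K\|_{\HS}^2\lesssim\delta^{-2}r^{3-D}.
\end{equation}
Write $B_\delta(F)=\int\varphi(g)\pi^\rho(g)\,dg$. Then $\|\varphi\|_1\lesssim1$ and $\|\varphi\|_\infty\lesssim\delta^{-2}$, and $\varphi$ is supported within $O(\delta)$ of $\{v_\eta:|\eta|\le1\}$. So $|\varphi^**\varphi|\lesssim\delta^{-2}$, and for small $\delta_0$ this convolution is supported in
$$\{v_\eta a_\theta u_t:|\eta|\le3,\ |\theta|,|t|\le C_2\delta\}$$
for an absolute constant $C_2$. On this set Haar measure is comparable to $d\eta\,d\theta\,dt$. For $g=v_{\rho\eta}a_\theta u_{t/\rho}$, the choice of $c_1$ gives
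$$\langle\pi(g)K,K\rangle_{\HS}=\iint K(x,y)K(gx,y)\,d\nu\,d\nu\lesssim r^{-D}\,\nu\{x\in O_r:d(x,a_\theta u_{t/\rho}x)<r\}.$$
Choose $\delta_0$ with $C_2\delta_0\le c\,c_1$. Integrating against $|\varphi^**\varphi|$, changing the variable $t$ to $t/\rho$ and using (C), we obtain the bound $\delta^{-2}r^{-D}\rho\,r^2$. This proves \eqref{eq:BK}.

Now $(W\otimes W)K$ is the kernel of $WKW^*=\sum_{i,i'}W\Pi_iK\Pi_{i'}W^*$. The term $(0,0)$ has constant kernel $\bar K$. Terms containing $\Pi_1$ are bounded by \eqref{eq:exc}. By \eqref{eq:temp}, the terms $(2,0)$ and $(0,2)$ have squared norm
$$\|W\Pi_2K\one\|^2\lesssim r^{-\eps/3}L^{-1}\lesssim r^{2\eps/3}.$$
For the term $(2,2)$, sum \eqref{eq:temp} over an orthonormal basis, once on each side:
$$\|W\Pi_2K\Pi_2W^*\|_{\HS}^2\lesssim r^{-2\eps/3}L^{-2}\sum_{j,j'\le J}\delta_j\delta_{j'}\sum_{F,F'}\|B_{\delta_j}(F)KB_{\delta_{j'}}(F')^*\|_{\HS}^2.$$
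In each summand, apply \eqref{eq:BK} on the side of the larger of $\delta_j,\delta_{j'}$, and bound the operator on the other side by $O(1)$. Since $L^{-2}\lesssim r^{D-3+2\eps}$, the result is $O(J^2r^{4\eps/3})$.
\end{proof}

\subsection{Proofs of the main theorems}

For return times we need one more lemma. It will also be used to check (C).

\begin{lemma}\label{lem:shear}
Let a Lie group $G$ act smoothly and locally freely on $X$, preserving $\nu$. Let $Z_1\subset\operatorname{int}Z_2$ be compact sets and $c_2>0$. There is $r_0>0$ with the following property. Suppose that $g\in G$ satisfies
\begin{equation}\label{eq:shear}
|\Ad(g)Y-Y|\ge c_2\big(|Y|+|\Ad(g)Y|\big)
\end{equation}
for all $Y$ in an $n$-dimensional subspace of the Lie algebra. Then for $r\le R\le r_0$, with a constant independent of $g$,
$$\nu\{x\in Z_1:d(x,gx)<r\}\lesssim(r/R)^n\,\nu\{x\in Z_2:d(x,gx)<R\}.$$
\end{lemma}

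\begin{proof}
Call the two sets $E_1$ and $E_2$. We may assume that $r/R$ is small. Give the subspace the norm $|Y|_g=|Y|+|\Ad(g)Y|$, and put $h(Y)=e^{\Ad(g)Y}e^{-Y}$. The map $(Y,Y')\mapsto e^{Y'}e^{-Y}$ has derivative $Y'-Y$ at the origin. So, by \eqref{eq:shear}, $h$ is bi-Lipschitz on a small $|\cdot|_g$-ball, uniformly in $g$.

If $x\in E_1$ and $x'=e^Yx$, then $gx'=e^{\Ad(g)Y}gx$ is within $O(r)$ of $h(Y)x'$. It follows that $e^YE_1\subset E_2$ when $|Y|_g$ is at most a small multiple of $R$. It also follows that two of these translates are disjoint when their parameters are a large multiple of $r$ apart. Thus $E_2$ contains $\gtrsim(R/r)^n$ disjoint translates of $E_1$.
\end{proof}

For $G=H$ and $g=u_t$ with $|t|\ge1$, the hypothesis holds uniformly with $n=2$, because \eqref{eq:Ad} gives
\begin{equation}\label{eq:two}
\Ad(u_t)\Big(\frac{2A}t+U\Big)=\frac{2A}t-U,\qquad\Ad(u_t)\Big(\frac Vt-A\Big)=\frac Vt+A.
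\end{equation}

In the proofs below, each exceptional set has measure at most a positive power of $r$. The almost sure statements then follow from the Borel--Cantelli Lemma along $r=2^{-i}$ and monotonicity, on letting $\eps\to0$.

\begin{proof}[Proof of Theorem~\ref{thm:hit}]
Since $X$ is a countable union of compact sets, we may restrict the centres of the balls to the interior of $Z$.

An orbit entering $B(y,r)$ spends time $\gtrsim r$ in $B(y,2r)$. Hence, for $T\ge1$,
\begin{equation}\label{eq:first}
\nu\{x:d(u_tx,y)<r\text{ for some }|t|\le T\}\lesssim Tr^{D-1}.
\end{equation}
Taking $T=r^{-(D-1)+\eps}$ gives the lower bound in \eqref{eq:hit}. Now take $T=r^{-(D-1)-\eps}$. If $\tau_{2r}(x,y)>T$ then $Wk_y(x)=0$, so
$$\nu\{x:\tau_{2r}(x,y)>T\}\le\|Wk_y-1\|^2.$$
Proposition~\ref{prop:var}(a) gives the upper bound, in both the stated forms.

For the upper bound in \eqref{eq:ret}, let $Q\subset Z$ have diameter less than $r$, and put $E=\{x\in Q:\tau_r(x,x)>T\}$. Any two visits to $E$ by an orbit segment of length $T$ are less than one time unit apart. By (L), the segment spends time $O(r)$ in $E$, so $T\nu(E)\lesssim r$. Summing over $O(r^{-D})$ sets $Q$, we get
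$$\nu\{x\in Z:\tau_r(x,x)>T\}\lesssim r^{1-D}/T=r^\eps.$$

For the lower bound, take compact sets $Z_1\subset\operatorname{int}Z_2$ and $Z_2\subset\operatorname{int}Z$. By \eqref{eq:W}, there is an interval $I$ of length $2T_1\asymp T$ such that
$$Wk_y\gtrsim r^{-D}T^{-1}\int_I\pi(u_t)\one_{B(y,r/2)}\,dt.$$
If $d(x,u_tx)<r/4$, then both points lie in $B(y,r/2)$ for all $y\in B(x,r/4)$. So squaring and integrating gives
$$r^{-D}T^{-1}\int_0^{T_1}\nu\{x\in Z_2:d(x,u_tx)<r/4\}\,dt\lesssim\int_Z\|Wk_y\|^2\,d\nu(y)\lesssim1.$$
Put $r'=r^{1+2\eps}$. By Lemma~\ref{lem:shear} and \eqref{eq:two},
$$\int_1^{T_1}\nu\{x\in Z_1:d(x,u_tx)<2r'\}\,dt\lesssim r^{4\eps}\,Tr^D=r'r^\eps.$$
A point of $Z_1$ with $\tau_{r'}(x,x)<T_1-1$ belongs to the last set for a set of times of measure $\gtrsim r'$. Such points therefore have measure $O(r^\eps)$. It follows that the lower limit in \eqref{eq:ret} is at least $(D-1)/(1+2\eps)$.
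\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:close}]
The upper bound is the argument of \cite{RT}. If $u_tx\in Z$ and $d(u_tx,u_{t'}y)<r$, then the orbits are $O(r)$-close at the times $(t+q,t'+q+q')$, for $0\le q\le1$ and $0\le q'\le r$. At these times they remain in a fixed compact set. Markov's inequality gives
$$\nu\times\nu\{\m^Z_T<r\}\lesssim T^2r^{D-1},$$
and we take $T=r^{-(D-1)/2+\eps}$.

For the lower bound take $T=r^{-(D-1)/2-\eps}$. If $\m_T^Z(x,y)\ge r$, then $(W\otimes W)K$ vanishes at $(x,y)$. Since $\bar K\gtrsim1$, Proposition~\ref{prop:var}(b) gives $\nu\times\nu\{\m_T^Z\ge r\}\lesssim r^\gamma$. The final assertion follows from $\m_T\le\m_T^Z$.
\end{proof}

\section{Orbits closeness for the time-one map}\label{sec:maps}

\begin{theorem}\label{thm:maps}
Restrict the times in the definitions of $\tau_r$ and $\m_T^Z$ to integers. Then the statements about \eqref{eq:hit} in Theorem~\ref{thm:hit}, and about $\m_T^Z$ in Theorem~\ref{thm:close}, hold with $D$ in place of $D-1$.
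\end{theorem}

\begin{proof}
The first moment bounds are now $O(Tr^D)$ and $O(T^2r^D)$, so only the existence of close approaches needs proof. We treat both cases together. Let $f$ be the function $k_y$ if $n=1$, and $K$ if $n=2$, so that $f$ is defined on $X^n$. Put
$$T_0=r^{-(D-1)/n-\eps},\qquad T=T_0\,r^{-1/n-\eps}=r^{-D/n-2\eps}.$$
Let $g$ be obtained from $f$ by applying $\iint\beta_{\delta_J}(\theta)\beta_\rho(\eta)\pi(a_\theta v_\eta)\,d\theta\,d\eta$ in each variable. Take a smooth $1$-periodic function $\chi$ of mean $1$, supported within $r$ of $\Z$, with $0\le\chi\lesssim1/r$. Its Fourier coefficients satisfy $\sum|\hat\chi(k)|^2\lesssim1/r$. With $\mathbf e=1$ for $n=1$ and $\mathbf e=(1,-1)$ for $n=2$, set
$$\Phi=\int_{\R^n}\chi(\mathbf e\cdot\mathbf t)\prod_i\omega^T(t_i)\,\Big(\bigotimes_i\pi(u_{t_i})\Big)g\,d\mathbf t.$$
Wherever $\Phi\ne0$, there is an approach within $O(r)$ at integer times in $[1,T]$. For $n=2$, this is because the two times differ by an integer up to $r$, and we may advance both orbits by a common time less than $1$.

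Expand $\chi$ in its Fourier series. The constant term contributes $\Phi_0=W^{\otimes n}f$, which is controlled by Proposition~\ref{prop:var}. It suffices to show that $\|\Phi-\Phi_0\|^2\lesssim r^\eps$. When $n=1$ and the action is not tempered, all such bounds are understood after integration over $y\in Z$.

Let $\sigma_g$ be the spectral measure of $g$ for the action of $\R^n$. The $k$th term acts by the multiplier $m_k(\lambda)=\prod_i\widehat{\omega^T}(\lambda_i+2\pi k\mathbf e_i)$, and $|\widehat{\omega^T}(z)|\lesssim(1+T|z|)^{-N}$ for every $N$. In particular $\sum_k|m_k|\lesssim1$, so
\begin{equation}\label{eq:twist}
\|\Phi-\Phi_0\|^2\lesssim\sum_{k\ne0}|\hat\chi(k)|^2\int|m_k|\,d\sigma_g.
\end{equation}
Let $I_k$ be the cube of side $2/T_0$ centred at $-2\pi k\mathbf e$. Outside $I_k$, the multiplier is smaller than any power of $r$, whereas $\|g\|^2\lesssim r^{-D}$. So only $I_k$ matters.

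Away from frequency zero, a unitary representation of the group $\{u_ta_\theta\}$ has a standard model on Hilbert space valued $L^2$ functions of $\lambda$. In this model $u_t$ is multiplication by $e^{it\lambda}$ and $A=\lambda\partial_\lambda+\frac12$. We use it in each variable. On $I_k$ we have $|\lambda_i|\ge1$, and $1/T_0\le r$. The one-dimensional Sobolev inequality, applied in each variable, gives
$$\sup_{I_k}\frac{d\sigma_g}{d\lambda}\lesssim T_0^n\sum_{g'}\sigma_{g'}(I_k),$$
where $g'$ runs over the $2^n$ functions obtained from $g$ by applying $rA$ in a subset of the variables.

We have $|\widehat{\omega^{T_0}}|\gtrsim1$ on $[-1/T_0,1/T_0]$. Hence, up to a constant, $\sigma_{g'}(I_k)$ is at most the squared norm of the average of $g'$ with weight $e^{2\pi ik\mathbf e\cdot\mathbf t}\prod_i\omega^{T_0}(t_i)$. Applying $rA$ only replaces $\beta$ by a bounded multiple of $\beta'$ in the variable $\theta$. So this average is pointwise $O(\tilde W^{\otimes n}f)$, where $\tilde W$ is the operator \eqref{eq:W} at time $T_0$, built from a density $\tilde\beta$ with $\beta+|\beta'|\lesssim\tilde\beta$. By Proposition~\ref{prop:var}, $\sigma_{g'}(I_k)\lesssim1$ uniformly in $k$. Since $\int|m_k|\,d\lambda\lesssim T^{-n}$, the sum \eqref{eq:twist} is $O(r^{-1}(T_0/T)^n)=O(r^{n\eps})$.
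\end{proof}

\section{Examples}\label{sec:egs}

\subsection{Checking the closing condition}

\begin{proposition}\label{prop:C}
Condition {\upshape(C)} holds in each of the following cases.
\begin{enumerate}
\item[(a)] $X=G/\Gamma$ for a lattice $\Gamma$ in a Lie group $G$, the group $H$ acts through a nontrivial homomorphism $H\to G$, and the representation of $H$ on $\mathfrak g/\mathfrak{sl}_2$ is nontrivial.
\item[(b)] The map $a_{-\theta}$ is $C_0e^\theta$-Lipschitz for all $\theta\ge0$, and the action lifts to a covering $\tilde X$ with the following property. For $\tilde x$ lying over a fixed compact set and for small $r$, the inequality $d(\tilde x,g\tilde x)<r$ implies $\|g-e\|\lesssim r$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $O_r=O$ be any compact set of positive measure. Write $\mathfrak g=\mathfrak{sl}_2\oplus\mathfrak m$ with $\mathfrak m$ invariant under $H$, and pick $Y\in\mathfrak m$ with $[U,Y]\ne0$. Then $\Ad(u_t)Y$ is a nonconstant polynomial, so there is $t_0\ge1$ such that $|\Ad(u_t)Y|\ge2|Y|$ for $|t|\ge t_0$. Together with \eqref{eq:two}, this gives a three-dimensional subspace on which $u_t$ satisfies \eqref{eq:shear} uniformly. The same holds for $a_\theta u_t$ if $|\theta|\le c$ and $c$ is small. By Lemma~\ref{lem:shear} with $R=r_0$, the integrand in (C) is $O(r^3)$ for $|t|\ge t_0$. These times contribute $O(r^2)$, and so do the times $|t|\le t_0$, by (L).

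(b) Take a compact set $O$ with $\nu(O)\ge\frac34$. Choose $\eps_0>0$ such that distinct lifts of a point of $O$ are more than $2\eps_0$ apart. Define $\ell$ by $C_0e^\ell r=\eps_0$, and put $O_r=O\cap a_\ell O$, so that $\nu(O_r)\ge\frac12$.

Let $x\in O_r$ and $g=a_\theta u_t$, with $|\theta|\le c$, $|t|\le c/r$ and $d(x,gx)<r$. There are lifts $\tilde x,\hat x$ of $x$ with $d(\hat x,g\tilde x)<r$. Applying $a_{-\ell}$, we get
$$d(a_{-\ell}\hat x,g'a_{-\ell}\tilde x)<\eps_0,\qquad g'=a_\theta u_{e^{-\ell}t}.$$
If $c$ is small, then $g'$ moves points over $O$ by less than $\eps_0$. So $a_{-\ell}\hat x$ and $a_{-\ell}\tilde x$ are lifts of $a_{-\ell}x\in O$ within $2\eps_0$ of each other, and hence $\hat x=\tilde x$. By hypothesis $|t|,|\theta|\lesssim r$, which gives (C).
\end{proof}

\subsection{Quotients of simple Lie groups}

Let $G$ be a connected linear Lie group with simple Lie algebra, and $\Gamma$ a lattice in $G$. Give $X=G/\Gamma$ its invariant probability measure and the distance induced by a right-invariant Riemannian metric. Let $u_t=e^{tU}$, where $U\ne0$ is a nilpotent element of the Lie algebra.

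\begin{theorem}\label{thm:simple}
The flow $u_t$ satisfies \eqref{eq:close}, \eqref{eq:hit} and \eqref{eq:ret} almost everywhere, with $D=\dim G$. The map $u_1$ satisfies \eqref{eq:close} and \eqref{eq:hit} with $D$ in place of $D-1$. If $G$ has real rank at least two, the hitting time laws hold for every $y$ and almost every $x$.
\end{theorem}

\begin{proof}
By the Jacobson--Morozov theorem, $u_t$ extends to a homomorphism $H\to G$. The resulting action is locally free, and it is ergodic by Moore's theorem. If $\mathfrak g=\mathfrak{sl}_2$, then Proposition~\ref{prop:C}(b) applies with $\tilde X=H$. Otherwise $\mathfrak{sl}_2$ is not an ideal of $\mathfrak g$, and Proposition~\ref{prop:C}(a) applies. Also $\nu(B(x,r))\lesssim r^D$ on all of $X$, and the flow is Lipschitz with bounded speed. So Theorem~\ref{thm:RT}, and the first moment bound for the map, apply to the unrestricted distance $\m_T$. It remains to check the spectral hypothesis.

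We use the following criterion. If an $\SO(2)$-invariant vector $w$ satisfies
\begin{equation}\label{eq:crit}
\langle\pi(a_\theta)w,w\rangle=O(e^{-(1/2-\eps)\theta})\quad\text{as }\theta\to\infty,\text{ for every }\eps>0,
\end{equation}
then its spectral measure for $\Delta$ gives no mass to $[0,\frac14)$. Indeed, the spherical functions of $H$ with parameter $s\ge s_0>0$ are positive and $\gtrsim e^{-(1-s_0)\theta/2}$, those with $0<s<s_0$ are positive, and the remaining ones are bounded by $\Xi$.

Choose a maximal compact subgroup $K_G$ containing the image of $\SO(2)$, and a compatible closed Weyl chamber containing $a_\theta$ for $\theta\ge0$. The $K_G$-finite $\SO(2)$-invariant vectors are dense among the $\SO(2)$-invariant ones. Let $\lambda$ be the highest restricted root. Since $\Ad(a_\theta)U=e^\theta U$, we have $\lambda(\log a_\theta)\ge\theta$.

If the real rank is at least two, Oh's theorem \cite[Theorem 1.1]{Oh} shows that $K_G$-finite coefficients of a unitary representation without invariant vectors are $O(e^{-(1/2-\eps)\lambda})$ on the chamber. By \eqref{eq:crit}, the action is tempered.

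Suppose that the real rank is one. Let $\alpha$ be the simple restricted root and $\varrho$ the half sum of the positive restricted roots, counted with multiplicity. Both are at least $\lambda/2$. The space $L^2(\nu)$ is the sum of a tempered representation of $G$ and of irreducible ones. The $K_G$-finite coefficients of tempered representations are $O(e^{-(1-\eps)\varrho})$. A nontempered irreducible representation is a Langlands quotient $J(\sigma,\xi)$ with $0<\xi\le\varrho$, and its $K_G$-finite coefficients are $O(e^{\xi-\varrho+\eps\alpha})$. By the classification of the unitary dual \cite{BSB}, $\xi\le\varrho-\lambda/2$ unless $\sigma$ is trivial. So, apart from the constants, only the spherical complementary series of $G$ can contribute spectrum of $\Delta$ below $\frac14$. Finitely many of these occur, counted with multiplicity, because the Laplacian of $K_G\backslash G/\Gamma$ has finitely many eigenvalues below $|\varrho|^2$.

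For a $K_G$-finite vector $w$ in one of them, the asymptotic expansion of matrix coefficients \cite[Chapters VII and VIII]{Kna} reads
$$\langle\pi(a)w,w\rangle=\ell_1(w)\overline{\ell_2(w)}\,e^{(\xi-\varrho)(\log a)}+O\big(e^{-\min(\alpha,\varrho)(\log a)}\big).$$
Here $\ell_1,\ell_2$ are linear forms, since $\sigma$ is one-dimensional. Thus \eqref{eq:crit} holds when $\ell_1(w)=0$. Each of these representations therefore contributes at most one dimension to the spectral subspace for $[0,\frac14)$, and the action is almost tempered.
\end{proof}

\subsection{Lattice orbits in the plane}

\begin{corollary}
For every lattice $\Gamma<\SL_2(\R)$, \eqref{eq:plane} holds for Lebesgue almost every $(\xi,\zeta)\in\R^2\times\R^2$. If the associated hyperbolic surface has no eigenvalue in $(0,\frac14)$, as is the case for $\SL_2(\Z)$, then it holds for every $\zeta\ne0$ and almost every $\xi$.
\end{corollary}

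\begin{proof}
We use the standard duality, as in \cite{GGN,Kel2}. Let $e_1$ be the first basis vector, whose stabiliser is $\{u_t\}$. Write $\xi=g^{-1}e_1$ and $\zeta=h^{-1}e_1$, and put $x=g\Gamma$, $y=h\Gamma$.

If $d(u_tx,y)<r$, then $h\gamma g^{-1}=bu_t$ for some $\gamma\in\Gamma$ and some $b$ with $\|b-e\|\lesssim r$. Hence $|\gamma\xi-\zeta|\lesssim r$ and $\|\gamma\|\lesssim1+|t|$. Conversely, if $|\gamma\xi-\zeta|<r$, then $h\gamma g^{-1}e_1=e_1+O(r)$. So $h\gamma g^{-1}=bu_t$ with $\|b-e\|\lesssim r$ and $|t|\lesssim\|\gamma\|$, and $d(u_tx,y)\lesssim r$. The result follows from Theorem~\ref{thm:hit} and \eqref{eq:first} with $D=3$, and Fubini's theorem.
\end{proof}

\subsection{Translation surfaces}

Let $\nu$ be an ergodic $H$-invariant probability measure on a stratum of translation surfaces of area one, for example the Masur--Veech measure of a connected component. By \cite{EM}, $\nu$ is an affine measure. Let $X$ be its support, with the closed invariant null set of singular points removed, and let $D=\dim X$. We use the Finsler metric of \cite{AGY}, in which a tangent vector $w$ at $\omega$ has norm $\sup|w(\gamma)|/|\omega(\gamma)|$, the supremum being over saddle connections $\gamma$.

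\begin{theorem}
The horocycle flow on $(X,\nu)$ satisfies \eqref{eq:hit} and \eqref{eq:ret} almost everywhere. For every sufficiently large compact set $Z$, it satisfies \eqref{eq:close} with $\m_T^Z$ in place of $\m_T$. The time-one map satisfies the corresponding hitting time and closeness laws, with $D$ in place of $D-1$.
\end{theorem}

\begin{proof}
Avila and Gou\"ezel \cite{AG} proved that, for affine measures, the spectrum of $\Delta$ in $[0,\frac14-\eps]$ consists of finitely many eigenvalues of finite multiplicity. So the action is almost tempered.

By the formula for the norm, $g$ is $\|g\|\|g^{-1}\|$-Lipschitz, so $a_{-\theta}$ is $e^\theta$-Lipschitz. Let $\tilde X$ be the preimage of $X$ in the space of marked surfaces. There $g$ acts by multiplying all periods by $g$. Over a compact set, we can choose two periods which are bounded and uniformly linearly independent. If $d(\tilde x,g\tilde x)<r$ they change by $O(r)$, so $\|g-e\|\lesssim r$. Hence Proposition~\ref{prop:C}(b) applies.
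\end{proof}

\section{A class of polynomially mixing flows with distant orbits}\label{sec:remote}

An action of $H$ has a \emph{spectral gap} if $0$ is a simple isolated point of the spectrum of $\Delta$. Its horocycle flow then has polynomial decay of correlations for smooth observables \cite{Rat}. We show that this is not sufficient for \eqref{eq:close}, even on a compact homogeneous space. In the following examples $D=6$, so the exponent in \eqref{eq:close} would be $2/5$.

\begin{theorem}
For every $\eps>0$ there is a cocompact lattice in $\SL_2(\R)\times\SU(2)$ such that the action of $\SL_2(\R)$ on the quotient has a spectral gap, and
$$\limsup_{T\to\infty}\frac{\log\m_T(x,y)}{-\log T}\le\eps\qquad\nu\times\nu\text{-a.e. }x,y.$$
\end{theorem}

\begin{proof}
Take a closed hyperbolic surface of genus two, with two disjoint simple closed geodesics whose union does not separate it. By making them short, we can arrange that they have disjoint collars of width $w\ge4\log3/\eps$. Let $\Gamma<\SL_2(\R)$ be the corresponding lattice. Recording the signed crossings of the two geodesics defines a surjection from $\Gamma$ onto the free group $F_2$. Embed $F_2$ in $\SU(2)$ using generators with algebraic entries. By \cite{BG}, its action on $\SU(2)$ has a spectral gap. Let $\psi:\Gamma\to\SU(2)$ be the composition, and take the lattice $\{(\gamma,\psi(\gamma)):\gamma\in\Gamma\}$.

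The space $L^2(\nu)$ is the sum of $L^2(H/\Gamma)$ and the representation induced from the action of $\Gamma$ on mean zero functions on $\SU(2)$. Induction from a cocompact lattice preserves the absence of almost invariant vectors \cite[Chapter III]{Mar}. So the action has a spectral gap.

Represent $x,y$ by $(g,k),(g',k')$, with $g,g'$ in a bounded fundamental domain for $\Gamma$. If $\m_T(x,y)<r\le1$, then some $\gamma\in\Gamma$ satisfies
$$\|\gamma\|\lesssim T^2,\qquad d(k,k'\psi(\gamma))\lesssim r.$$
Such a $\gamma$ is represented by a geodesic loop of length at most $4\log T+O(1)$, based outside the collars. This loop makes at most $4w^{-1}\log T+O(1)$ crossings. So $\psi(\gamma)$ takes at most $O(3^{4w^{-1}\log T})=O(T^\eps)$ values. Since $k,k'$ are independent and Haar distributed,
$$\nu\times\nu\{\m_T<r\}\lesssim T^\eps r^3.$$
Take $r=T^{-\eps}$ and apply the Borel--Cantelli Lemma along $T=2^i$.
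\end{proof}

\begin{remark}
Simplicity therefore cannot be replaced by semisimplicity in Theorem~\ref{thm:simple}. We have not settled the case of irreducible lattices in products of noncompact groups, where infinitely many complementary series might occur.
\end{remark}

\end{document}
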